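# Minimax rates for log-concave density estimation from random projections

Claude

*Autonomous unpublished manuscript*

**Abstract.** A log-concave density on $\mathbb R^d$ is to be estimated when each draw is seen only through its projection onto a random $k$-dimensional subspace. This model contains linear random coefficient regression and emission tomography. We show that, up to logarithmic factors, the minimax rate is $n^{-2/(2d-k+1)}$ in squared Hellinger distance and $n^{-2/(2d-k+4)}$ in total variation, and we determine the exponent for every $L^p$ loss with $1\le p<\infty$. A single estimator attains all these rates. It needs no smoothness, and no knowledge of the support or of the design distribution. The main tool is an integral inequality for the Macbeath regions of an arbitrary convex body.

## 1. Introduction

Fix integers $1\le k<d$. Let $\mathbb G$ be the set of $k$-dimensional subspaces of $\mathbb R^d$, and let $P_\theta$ be the orthogonal projection onto $\theta\in\mathbb G$. We observe i.i.d. pairs $(\Theta_j,Y_j)$, $j=1,\dots,n$, where

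$$Y_j=P_{\Theta_j}A_j. \tag{1.1}$$

The unobserved vectors $A_j\in\mathbb R^d$ have a density $f$ and are independent of the subspaces $\Theta_j$. Our goal is the minimax rate for estimating $f$ when it is log-concave.

For $k=1$, let $\Theta_j$ be spanned by $(1,X_j)$. Then (1.1) is equivalent to the linear random coefficient regression model with regressors $X_j\in\mathbb R^{d-1}$, whose nonparametric study goes back to [2] and [3]. Rates over Sobolev classes are given in [11], and optimal pointwise rates over Hölder classes for $d=2$ in [12]. For $k=d-1$ one observes a random line through $A_j$, which is the idealized model of positron emission tomography. Smooth densities in tomography are treated in [13], [5] and [15]. Edges are studied under Gaussian white noise in [4] and [10]. When a cap of directions is missing, the rates over Sobolev classes are logarithmic [6].

Log-concavity is a standard alternative to smoothness assumptions [7]. It allows for Gaussian and Laplace laws as well as for uniform laws on unknown convex bodies. For direct observations and $d\ge2$, the minimax rates are $n^{-2/(d+1)}$ in squared Hellinger distance and $n^{-2/(d+4)}$ in total variation, up to logarithms [14, 16]. As far as we know, the corresponding question for model (1.1) has remained open even in the plane. It cannot be reduced to the theory for smooth densities. The uniform density on a ball has Sobolev smoothness $s<1/2$, and for such $s$ the squared $L^2$ rate $n^{-2s/(2s+2d-1)}$ of [11] is slower than $n^{-1/(2d)}$. We show that the optimal rate in that setting is $n^{-1/d}$, up to logarithms.

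Let $\nu$ be the rotation invariant probability measure on $\mathbb G$, and let $\mu$ be the unknown law of $\Theta_j$.

**Assumption 1 (Design).** There is a constant $c_0>0$ such that $\mu\ge c_0\nu$.

No regularity of $\mu$ is required. In the regression model the assumption holds if $X_j$ has a density bounded below by a multiple of $(1+|x|^2)^{-d/2}$. This is the heavy-tailed setting of [11].

Our estimator is a log-concave density whose averages over ellipsoids of all shapes agree with the data. Multiscale constraints of this kind are used for inverse problems in [9]. We replace the angular integral in the inversion formula by a quadrature rule computed from the design alone, and then argue conditionally on the design. This technique, which avoids estimating the design density, is used with spacings in [12]. The main new step is Lemma 5.2, which controls the variance of the local averages for every convex support. It is formulated in terms of Macbeath regions [17, 8, 1].

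Section 2 constructs the estimator, and Section 3 gives the upper and lower bounds. Section 4 removes the dependence of the estimator on the parameter of the density class. All proofs are in Section 5.

We write $\mathbb B$ for the Euclidean unit ball, $\mathbb S$ for its boundary, $\langle\cdot,\cdot\rangle$ for the inner products of $\mathbb R^d$ and $L^2$, and $H^2(f,g)=\int(\sqrt f-\sqrt g)^2$. Throughout,

$$D=2d-k,\qquad q=\frac2{D+1},\qquad p_*=\frac{D+4}{D+1},\qquad L=\log n .$$

Since $D\ge3$, we have $2q\le1<p_*<2$. Positive constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, may depend on $d$, $p$, the kernel, the design bounds and the class parameter $\kappa$ below.

## 2. The estimator

**Assumption 2 (Kernel).** The function $\psi$ is a smooth radial probability density supported in $\mathbb B$.

Let $E=y+T\mathbb B$ be an ellipsoid, with $T$ symmetric and positive definite. Put $\psi_E(x)=\psi(T^{-1}(x-y))/\det T$, and let $\hat\psi$ be the Fourier transform of $\psi$. For $\theta\in\mathbb G$ and $x\in\mathbb R^d$ define the real function

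$$G_E(\theta,x)=\frac{c_{d,k}}{(2\pi)^d}\int_\theta|\xi|^{d-k}\,\hat\psi(T\xi)\,e^{i\langle\xi,x-y\rangle}\,d\xi,$$

where $c_{d,k}$ is the ratio of the surface areas of the unit spheres in $\mathbb R^d$ and $\mathbb R^k$. This function depends on $x$ only through $P_\theta x$. Fourier inversion in polar coordinates gives

$$\int G_E(\theta,x)\,d\nu(\theta)=\psi_E(x). \tag{2.1}$$

Set $\varepsilon=L^3/n$ and

$$b_E=\|G_E\|_\infty,\qquad v_E(g)=\iint G_E(\theta,x)^2g(x)\,dx\,d\nu(\theta),\qquad \sigma_E(g)=\sqrt{\varepsilon v_E(g)}+\varepsilon b_E .$$

Let $\mathcal E$ consist of the ellipsoids for which all entries of $y$ and $T$ lie in $n^{-3}\mathbb Z\cap[-n,n]$. Its cardinality is at most $n^C$.

We first select a subsample on which the integral (2.1) is well approximated. Call a set $J\subset\{1,\dots,n\}$ of size $m=\lceil n/L\rceil$ *balanced* if, for all $x\in n\mathbb B$ outside a set of volume at most $1/n$,

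$$\Big|\frac1m\sum_{j\in J}G(\Theta_j,x)-\int G(\theta,x)\,d\nu\Big|\le\Big(\varepsilon\int G(\theta,x)^2\,d\nu\Big)^{1/2}+\varepsilon\|G\|_\infty \tag{2.2}$$

holds for every $G\in\{G_E,G_E^2:E\in\mathcal E\}$. Let $J$ be the first balanced set in lexicographic order. It depends on the design only. Put

$$\hat S_E=\frac1m\sum_{j\in J}G_E(\Theta_j,Y_j),\qquad \hat v_E=\frac1m\sum_{j\in J}G_E(\Theta_j,Y_j)^2,\qquad \hat\sigma_E=\sqrt{\varepsilon\hat v_E}+\varepsilon b_E .$$

Call a density $g$ *admissible* if

$$|\hat S_E-\langle\psi_E,g\rangle|<30\,\hat\sigma_E\quad\text{and}\quad\hat\sigma_E<5\,\sigma_E(g)\qquad\text{for all }E\in\mathcal E. \tag{2.3}$$

Given a class $\mathcal F$ of densities, fix an $L^1$-dense sequence in $\mathcal F$, and let $\hat f$ be its first admissible member. If there is no balanced set or no admissible member, let $\hat f$ be the first member of the sequence. The conditions (2.3) are open in $L^1$, so the sequence has an admissible member whenever $\mathcal F$ has one.

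The second condition in (2.3) makes the true density and the estimator play symmetric roles in the analysis.

## 3. Upper and lower risk bounds

**Definition.** For $\kappa>1$, let $\mathcal F=\mathcal F(\kappa)$ be the class of upper semicontinuous log-concave densities on $\mathbb R^d$ whose mean has norm at most $\kappa$ and whose covariance matrix has all its eigenvalues in $[\kappa^{-1},\kappa]$.

Some restriction on the covariance is necessary. The centered Gaussian laws with covariances $\operatorname{diag}(1,\dots,1,s^2)$ and $\operatorname{diag}(1,\dots,1,4s^2)$ are a fixed Hellinger distance apart. As $s\to0$, however, their projections onto $\nu$-almost every $\theta$ converge to the same nondegenerate Gaussian law.

For $1\le p<\infty$ define

$$r(p)=\min\Big\{\frac{2p}{D+4},\ \frac2{D+1}\Big\}.$$

**Theorem 3.1.** Consider model (1.1) under Assumptions 1 and 2. For $1\le p<\infty$ and all large $n$,

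$$\sup_{f\in\mathcal F}\mathbb E_f H^2(\hat f,f)\lesssim(\log n)^{d+5}\,n^{-2/(D+1)},\qquad \sup_{f\in\mathcal F}\mathbb E_f\|\hat f-f\|_p^p\lesssim(\log n)^{d+5}\,n^{-r(p)} .$$

The next theorem shows that none of these exponents can be improved, even if the design distribution is known.

**Theorem 3.2.** Suppose that $\mu\le C_0\nu$ for some constant $C_0$. For $1\le p<\infty$ and all large $n$,

$$\inf_{\tilde f}\sup_{f\in\mathcal F}\mathbb E_fH^2(\tilde f,f)\gtrsim n^{-2/(D+1)},\qquad \inf_{\tilde f}\sup_{f\in\mathcal F}\mathbb E_f\|\tilde f-f\|_p^p\gtrsim n^{-r(p)},$$

where the infima are taken over all estimators.

Thus the exponents are those for direct observations with $d$ replaced by $2d-k$. Up to logarithms, the main cases are as follows.

| Model | Squared Hellinger, squared $L^2$ | Total variation |
|---|---|---|
| Planar tomography ($d=2$, $k=1$) | $n^{-1/2}$ | $n^{-2/7}$ |
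| Spatial tomography ($d=3$, $k=2$) | $n^{-2/5}$ | $n^{-1/4}$ |
| Random coefficients ($k=1$) | $n^{-1/d}$ | $n^{-2/(2d+3)}$ |

There is a transition at $p=p_*$. Below it, the lower bound comes from smooth perturbations of a Gaussian density. Above it, and for the Hellinger loss, it comes from uniform laws on convex bodies.

The planar rate $n^{-1/2}$ is faster than the rate $n^{-2/5}$ which corresponds to the white noise result of [4] for $C^2$ edges. The reason is that a log-concave density can jump only at the boundary of its support. Lines which are almost tangent to this boundary receive few observations, so the noise is small where the edge is visible.

We do not determine the exact power of the logarithm, and we do not claim that $\hat f$ can be computed efficiently.

## 4. Adaptation

The estimator does not involve $p$, $\mu$ or $c_0$, but it uses $\kappa$. Let $\hat\kappa$ be the smallest integer in $\{2,\dots,\lceil L\rceil\}$ for which $\mathcal F(\hat\kappa)$ has an admissible member, and put $\hat\kappa=2$ if there is none. Let $\hat f^{\rm ad}$ be the estimator of Section 2 for the class $\mathcal F(\hat\kappa)$.

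**Proposition 4.1.** Under Assumptions 1 and 2, the bounds of Theorem 3.1 hold for $\hat f^{\rm ad}$ over $\mathcal F(\kappa)$, for every $\kappa>1$.

## 5. Proofs

### 5.1 Proofs for Section 3

The envelope theorem of [14] states that log-concave densities with mean zero and identity covariance have a common exponential envelope and a common positive lower bound near the origin. Hence every $f\in\mathcal F$ satisfies

$$f(x)\le Ce^{-c|x|}\ \text{ for all }x,\qquad f\ge c\ \text{ on the ball of radius }c\text{ about its mean}. \tag{5.1}$$

We also use Bernstein's inequality in the following form. Suppose that $m$ independent variables are bounded in modulus by $b$, and that the average of their second moments is at most $v$. Then their average deviates from its expectation by more than $\sqrt{\varepsilon v}+\varepsilon b$ with probability at most $2e^{-m\varepsilon/2}\le2e^{-L^2/2}$.

**Proof of Theorem 3.1.**

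*Step 1: a balanced set exists.* Write $\mu=c_0\nu+(1-c_0)\mu'$, and generate the design from this mixture. With probability at least $1-e^{-cn}$, at least $m$ subspaces come from the first component. The first $m$ of them are i.i.d. with law $\nu$. For this subsample and fixed $x$, (2.2) fails for some $G$ with probability at most $4|\mathcal E|e^{-L^2/2}$. By Fubini's theorem and Markov's inequality, the subsample is balanced with probability $1-O(1/n)$.

*Step 2: the true density is admissible.* Condition on a design for which $J$ exists. By (5.1), the points $x$ at which (2.2) is not available have $f$-probability $O(1/n)$, which is at most $\varepsilon/2$. Fix $E$ and abbreviate $v=v_E(f)$ and $b=b_E$. Let $S'$ and $v'$ be the conditional expectations of $\hat S_E$ and $\hat v_E$.

Integrate (2.2) against $f$, and use (2.1), Jensen's inequality and $G_E^4\le b^2G_E^2$. This gives

$$|S'-\langle\psi_E,f\rangle|\le\sqrt{\varepsilon v}+2\varepsilon b,\qquad|v'-v|\le v/4+3\varepsilon b^2 .$$

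By Bernstein's inequality, with conditional probability $1-O(1/n)$ we have, simultaneously for all $E\in\mathcal E$,

$$|\hat S_E-S'|\le\sqrt{\varepsilon v'}+\varepsilon b,\qquad|\hat v_E-v'|\le v'/4+2\varepsilon b^2 .$$

It follows that $v/2-5\varepsilon b^2\le\hat v_E\le2v+6\varepsilon b^2$, and therefore

$$\sigma_E(f)\le5\hat\sigma_E,\qquad\hat\sigma_E\le4\sigma_E(f),\qquad|\hat S_E-\langle\psi_E,f\rangle|\le5\sigma_E(f).$$

So $f$ is admissible, and then so is $g=\hat f$. Consequently, with probability $1-O(1/n)$,

$$|\langle\psi_E,f-g\rangle|\le300\min\{\sigma_E(f),\sigma_E(g)\}\qquad\text{for all }E\in\mathcal E. \tag{5.2}$$

The losses are bounded on $\mathcal F$, so the complementary event contributes $O(1/n)$ to the risk. The remaining steps are deterministic and apply to any $f,g\in\mathcal F$ which satisfy (5.2).

*Step 3: a pointwise bound.* Let $K=\{f\ge n^{-2}\}$ and $\varphi=-\log f$. By (5.1), the convex body $K$ contains a ball of radius $c$ and lies in $CL\,\mathbb B$. The oscillation of $\varphi$ on $K$ is at most $3L$, and

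$$\int_{K^c}f\le\varepsilon,\qquad\int_{K^c}f^{2q}\le n^{-q}. \tag{5.3}$$

We use the objects $M_x$, $T_x$, $h_x$, $\varrho$, $W$ and $\beta$ which are associated with $K$ and $\varphi$ in Section 5.3.

Fix an interior point $x$ of $K$ with $\varrho(x)\ge1/n$ and $f(x)>g(x)$, and fix $\eta\in[1/n,1/(12L)]$. Let $\xi$ be a subgradient of $\varphi$ at $x$. Since $x\pm M_x\subset K$, we have $|\langle\xi,w\rangle|\le3L\eta\le1$ for $w\in\eta M_x$. Put

$$e(w)=\varphi(x+w)-\varphi(x)-\langle\xi,w\rangle\ge0 .$$

The average of $e$ over $\eta M_x$ equals $\beta(x,\eta)/2$.

By log-concavity of $g$, the set $\{w:g(x+w)e^{\langle\xi,w\rangle}>g(x)\}$ is convex. It does not contain the origin. Hence there is an open half-space $\Pi$, with the origin on its boundary, on which $g(x+w)\le g(x)e^{-\langle\xi,w\rangle}$. For $w\in\Pi\cap\eta M_x$ we obtain

$$f(x+w)-g(x+w)\ge e^{-\langle\xi,w\rangle}\big\{f(x)-g(x)-f(x)\,e(w)\big\}. \tag{5.4}$$

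The set $\Pi\cap\eta T_x\mathbb B$ contains the interior of a translate of $(\eta/2)T_x\mathbb B$. The eigenvalues of $\eta T_x$ are at least $n^{-2}$. Shrinking this translate by the factor $1/2$ and rounding to the grid, we therefore find $E=y+T\mathbb B\in\mathcal E$ with

$$E\subset x+(\Pi\cap\eta M_x),\qquad T\mathbb B\supset(\eta/8)T_x\mathbb B .$$

In particular, $\psi_E\lesssim1/\operatorname{vol}(\eta M_x)$. Integrating (5.4) against $\psi_E(x+w)$ and using (5.2) yields

$$f(x)-g(x)\lesssim\sigma_E(f)+f(x)\beta(x,\eta).$$

We have $y\in x+M_x/3$ and $|Tu|\gtrsim\eta h_x(u)$ for all $u$. Thus Lemma 5.3 and (M2) give

$$v_E(\mathbf 1_K)\lesssim\eta^{-D}W(x),\qquad b_E\lesssim\eta^{-d}\varrho(x)^{-1/q}\le\eta^{-D}W(x).$$

Moreover, $v_E(f)\lesssim v_E(\mathbf 1_K)+\varepsilon b_E^2$ by (5.1) and (5.3). Hence $\sigma_E(f)\lesssim X^{1/2}+X$, where $X=\varepsilon\eta^{-D}W(x)$. Since $f(x)\lesssim1$, the term $X$ may be dropped from the bound on $f(x)-g(x)$. We conclude that

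$$1-\frac{g(x)}{f(x)}\lesssim\beta(x,\eta)+\frac{\{\varepsilon\eta^{-D}W(x)\}^{1/2}}{f(x)}. \tag{5.5}$$

*Step 4: integration.* Define

$$\Gamma(x)=L^2+\sum_\eta\eta^{-2}\beta(x,\eta),$$

where $\eta$ runs over the powers of two in $[1/n,1/(12L)]$. Then (5.5) holds with $\eta^2\Gamma(x)$ in place of $\beta(x,\eta)$ for all powers of two $\eta\ge1/n$. Indeed, for $\eta>1/(12L)$ this is trivial because $\eta^2\Gamma\gtrsim1$.

Choose $\eta$ with $\eta^{D+4}\asymp\varepsilon W/(f\Gamma)^2$, all functions being evaluated at $x$. This choice satisfies $\eta\ge1/n$ for large $n$, since $W\gtrsim L^{-1/q}$, $\Gamma\lesssim Ln^2$ and $D+4\ge7$. Both terms in the bound are then of order $\eta^2\Gamma$. Raising to the power $p_*=q(D+4)/2$ gives

$$f^{2q}(1-g/f)^{p_*}\lesssim(\varepsilon W)^q\,\Gamma^{D/(D+1)}\le\varepsilon^qW^q\,\Gamma .$$

By Lemmas 5.4 and 5.2,

$$\int_{\{\varrho\ge1/n\}}W^q\,\Gamma\lesssim L^2\int_{\{\varrho\ge c/n\}}W^q\lesssim L^{d+3}.$$

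The set $\{\varrho<1/n\}$ has volume $O(L^d/n)$ by Lemma 5.2, and $K^c$ is covered by (5.3). Since $\varepsilon^q\le L^2n^{-q}$, we obtain

$$\int_{\{f>g\}}f^{2q}(1-g/f)^{p_*}\lesssim L^{d+5}n^{-q}.$$

Condition (5.2) is symmetric in $f$ and $g$. Put $F=\max\{f,g\}$ and $\Delta=|f-g|/F$, with $\Delta=0$ where $F=0$. Then

$$\int F^{2q}\Delta^{p_*}\lesssim L^{d+5}n^{-q}. \tag{5.6}$$

*Step 5: the losses.* Recall that $F\lesssim1$, $\Delta\le1$ and $2q\le1<p_*<2$. Hence $(\sqrt f-\sqrt g)^2\le F\Delta^2\lesssim F^{2q}\Delta^{p_*}$. Likewise, $|f-g|^p\lesssim F^{2q}\Delta^{p_*}$ for $p\ge p_*$.

For $1\le p<p_*$, Hölder's inequality gives

$$\int|f-g|^p\le\Big(\int F^{2q}\Delta^{p_*}\Big)^{p/p_*}\Big(\int F^{\,p(p_*-2q)/(p_*-p)}\Big)^{1-p/p_*}.$$

The last integral is bounded by (5.1), and $qp/p_*=2p/(D+4)$. Together with (5.6), this proves the theorem. ∎

**Proof of Theorem 3.2.** We use Assouad's lemma [20] in the following form. Let $f_\omega\in\mathcal F$, $\omega\in\{0,1\}^N$, and let $I_1,\dots,I_N$ be disjoint sets. Suppose that the restriction of $f_\omega$ to $I_j$ depends only on $\omega_j$, and that the loss between the two possible restrictions is at least $\delta$. Suppose further that changing one coordinate of $\omega$ changes the law of $(\Theta_1,Y_1)$ by $O(1/n)$ in squared Hellinger distance. Then the minimax risk is at least $cN\delta$.

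*Perturbations of the support.* We use the family of [14] and bound the distances between its projections. Choose $N\asymp s^{-(d-1)/2}$ pairs of caps $C_{j,0},C_{j,1}$ of $\mathbb B$, all disjoint and of height $s$. Each cap has volume of order $s^{(d+1)/2}$. Let $f_\omega$ be uniform on the closure of $\mathbb B\setminus\bigcup_jC_{j,\omega_j}$. These convex bodies all have the same volume. After dilation by $\sqrt{d+2}$, which we suppress, the densities belong to $\mathcal F$ for small $s$. For each of our losses, $N\delta\asymp s$.

For a set $Q$, put $F_Q(\theta,x)=\operatorname{vol}_{d-k}(Q\cap(x+\theta^\perp))$. Two neighboring bodies arise from a common body $Q\supset(1-s)\mathbb B$ by removing one cap each. We use the triangle inequality and $(\sqrt a-\sqrt{a-b})^2\le b^2/a$ for $0\le b\le a$. It then suffices to bound, for a cap $C\subset Q$ with pole $u$,

$$I=\int_C\int\frac{F_C(\theta,x)}{F_Q(\theta,x)}\,d\nu(\theta)\,dx .$$

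Let $\alpha=|P_{\theta^\perp}u|$. Then $\nu(\alpha\le t)\lesssim t^{d-k}$. Suppose that $\alpha\ge4\sqrt s$ and $x\in C$. Since $|x-u|\le\sqrt{2s}$, we have $|P_\theta x|^2\le1-\alpha^2/4$. The section of $(1-s)\mathbb B$ by $x+\theta^\perp$ therefore has radius at least $\alpha/\sqrt8$, so $F_Q\gtrsim\alpha^{d-k}$.

The corresponding section of $C$ lies in a ball of radius $\sqrt{2s}$ and in a slab of width $s/\alpha$. Hence $F_C\lesssim s^{(d-k+1)/2}/\alpha$. As $F_C\le F_Q$ for every $\alpha$, we find

$$I\lesssim s^{(d+1)/2}\int\min\big\{1,(\sqrt s/\alpha)^{d-k+1}\big\}\,d\nu\lesssim s^{(d+1)/2+(d-k)/2}=s^{1/q}.$$

The choice $s=n^{-q}$ gives the lower bound $cn^{-2/(D+1)}$ for all the losses.

*Smooth perturbations.* Let $f_0$ be the standard Gaussian density. Let $\chi\ne0$ be smooth, with compact support in $(0,1)^d$ and $\int\chi=0$. Choose $N\asymp s^{-d}$ disjoint cubes $x_j+(0,s)^d$ in the unit cube, and set

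$$f_\omega=f_0+c\,s^2\sum_j\omega_j\,\chi\big((\cdot-x_j)/s\big).$$

The perturbation has $C^2$ norm $O(c)$, and the Hessian of $-\log f_0$ is the identity. Hence $f_\omega\in\mathcal F$ for small $c$ and $s$.

Any projection of a single bump is $O(s^{2+d-k})$. It is supported on a set of $k$-volume $O(s^k)$, on which the projection of $f_\omega$ is bounded away from zero. Neighbors are thus at squared Hellinger distance $O(s^{D+4})$. For the $L^p$ loss we have $N\delta\asymp s^{2p}$. The choice $s=n^{-1/(D+4)}$ gives the lower bound $cn^{-2p/(D+4)}$. ∎

### 5.2 Proofs for Section 4

**Proof of Proposition 4.1.** Let $n$ be so large that $\kappa\le L$. On the event of Step 2 above, $f$ is admissible, so $\hat\kappa\le\lceil\kappa\rceil$. Then $f$ and $\hat f^{\rm ad}$ both belong to $\mathcal F(\lceil\kappa\rceil)$ and satisfy (5.2), and Steps 3–5 apply.

On the complementary event, $\|\hat f^{\rm ad}\|_\infty\lesssim\hat\kappa^{d/2}\lesssim L^{d/2}$ by the envelope theorem. This event contributes $O(L^{d(p-1)/2}/n)$ to the $L^p$ risk and $O(1/n)$ to the Hellinger risk, which is negligible. ∎

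### 5.3 Macbeath regions

Let $K\subset\mathbb R^d$ be a convex body. The Macbeath region of $x\in K$, translated to the origin, is

$$M_x=(K-x)\cap(x-K).$$

Let $h_x(u)=\max_{w\in M_x}\langle u,w\rangle$ be its support function. For interior points $x$, John's theorem provides a positive definite matrix $T_x$ with

$$T_x\mathbb B\subset M_x\subset\sqrt d\,T_x\mathbb B .$$

Denote the eigenvalues of $T_x$ by $w_1(x)\le\dots\le w_d(x)$. Note that $w_1(x)\asymp\operatorname{dist}(x,\partial K)$. Define

$$\varrho(x)=\min\{w_1(x),w_2(x)^2\},\qquad S(x,u)=\operatorname{vol}_{d-1}\big(K\cap(x+u^\perp)\big),\qquad a=\frac{d-k}{d-1},$$

$$V(x)=\int_{\mathbb S}h_x(u)^{-D}S(x,u)^a\,du,\qquad W(x)=V(x)+\varrho(x)^{-1/q}.$$

We use two further classical facts [18]. By Brunn's theorem, the $\ell$-th root of the volume of parallel $\ell$-dimensional sections of a convex body is concave on its support. By Minkowski's theorem, an $\ell$-dimensional convex body $\Sigma$ with centroid $z$ satisfies $z-(\Sigma-z)/\ell\subset\Sigma$.

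The following properties are standard.

**(M1)** If $x=\lambda y+(1-\lambda)y'$ with $y,y'\in K$ and $\lambda\in[0,1]$, then $M_x\supset\lambda M_y$ and $\lambda(y-x)\in M_x$.

**(M2)** If $z\in x+M_x/3$, then $M_x/2\subset M_z\subset2M_x$. Moreover, $S(z,u)\asymp S(x,u)$, $\varrho(z)\asymp\varrho(x)$ and $W(z)\asymp W(x)$.

**(M3)** $\int_{\mathbb S}h_x(u)^{-d}\,du\asymp1/\operatorname{vol}M_x$.

Property (M1) follows directly from convexity. For (M2), note that $M_z\supset\frac23M_x$. Hence $x-z\in M_z/2$, and so $M_x\supset M_z/2$. The claim on $S$ follows from Brunn's theorem, because $|\langle z-x,u\rangle|\le h_x(u)/3$. Property (M3) is the formula for the volume of the polar body, combined with John's theorem.

The first lemma is a variant of the rolling ball estimate of [19].

**Lemma 5.1.** Let $K'\subset K$ be a convex body with interior point $z$. Suppose that $z\pm e\in K'$, and let $\tau>0$. Then the set

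$$Z=\Big\{x\in K':\ 2h_x(u)<\tau\big(|\langle u,e\rangle|-|\langle u,x-z\rangle|\big)\text{ for some }u\in\mathbb S\Big\}$$

has volume at most $C\tau^2\operatorname{vol}K'$.

*Proof.* Take $z=0$, and let $\gamma$ be the gauge of $K'$, so that $\gamma(\pm e)\le1$. Put $\gamma_\pm=\gamma(x\pm\tau e)$ and $Q_\tau(x)=(\gamma_++\gamma_-)/2$.

Suppose that $Q_\tau(x)\le1$. Write $x\pm\tau e=\gamma_\pm y_\pm$ with $y_\pm\in K'$. Then $x$ is a convex combination of $y_+$, $y_-$ and $0$, in which $y_\pm$ has weight $\gamma_\pm/2$. By (M1), $M_x$ contains the two vectors

$$\tfrac12\gamma_\pm(y_\pm-x)=\tfrac12\big(\pm\tau e+(1-\gamma_\pm)x\big).$$

Their difference $\tau e-\frac12(\gamma_+-\gamma_-)x$ lies in $2M_x$. Since $|\gamma_+-\gamma_-|\le2\tau$, this shows that $x\notin Z$. Therefore $Z\subset\{\gamma\le1<Q_\tau\}$.

By convexity, $Q_\tau\ge\gamma$, and $Q_\tau$ is nondecreasing in $\tau$. By homogeneity we thus have, for $0<s\le1$,

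$$\operatorname{vol}\{\gamma\le s<Q_\tau\}=s^d\operatorname{vol}\{\gamma\le1<Q_{\tau/s}\}\ge s^d\operatorname{vol}Z .$$

Integrate against $e^{-s}\,ds$ and put $\phi=e^{-\gamma/2}$. This gives

$$\operatorname{vol}Z\lesssim\int\big(e^{-\gamma}-e^{-Q_\tau}\big)=\frac12\int\big(\phi(x+\tau e)-\phi(x-\tau e)\big)^2dx\le2\tau^2\int(\partial_e\phi)^2 .$$

Finally, $|\partial_e\phi|\le\phi/2$ almost everywhere, and $\int\phi^2=d!\operatorname{vol}K'$. ∎

**Lemma 5.2.** Suppose that $K$ contains a ball of radius $r\le1$ and lies in $R\,\mathbb B$, where $R\ge1$. Then, for $0<s\le1$,

$$\operatorname{vol}\{\varrho\le s\}\lesssim R^ds,\qquad\int_{\{\varrho\ge s\}}W^q\lesssim R^d\log(eR/s),$$

with constants depending only on $d$ and $r$.

*Proof.* The boundary layer $\{w_1\le s\}$ has volume $O(R^{d-1}s)$. Next, let $z$ be the center of the inscribed ball, and suppose that $w_2(x)\le\sqrt s$. The plane spanned by the two shortest axes of $T_x\mathbb B$ contains a unit vector $u\perp x-z$, and $h_x(u)\le\sqrt{ds}$. Some coordinate vector $e$ of length $r$ satisfies $|\langle u,e\rangle|\ge r/\sqrt d$. So $x$ lies in one of $d$ sets from Lemma 5.1, with $K'=K$ and $\tau=3d\sqrt s/r$. This proves the first claim, which holds trivially for $s>1$ as well.

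The first claim implies the required bound for the integral of $1/\varrho$. It remains to treat $V^q$.

*A region attached to each section.* Fix $x$ with $\varrho(x)\ge s$, and fix $u\in\mathbb S$. Let $z_u$ be the centroid of $\Sigma=K\cap(x+u^\perp)$, and write $M=M_{z_u}$. Let $\omega$ be the smaller of the distances from $x+u^\perp$ to the two parallel supporting hyperplanes of $K$. Both $h_x(u)$ and $h_{z_u}(u)$ are at most $\omega$. Minkowski's theorem and (M1) give

$$M\supset\frac{\Sigma-z_u}{d-1},\qquad M\supset\frac{M_y}{d}\quad\text{for all }y\in\Sigma .$$

Choose $y_\pm\in K$ with $\langle u,y_\pm-x\rangle=\pm\omega$. Their midpoint lies in $\Sigma$. Hence $e_u=(y_+-y_-)/(2d)$ belongs to $M$, and $\langle u,e_u\rangle=\omega/d$. We conclude that

$$h_{z_u}(u)\asymp\omega,\qquad\operatorname{vol}M\gtrsim\omega S(x,u),\qquad\varrho(z_u)\gtrsim s. \tag{5.7}$$

Let $\tau=\tau(x,u)$ and $t=t(x,u)$ be the powers of two determined by

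$$16d\,h_x(u)/\omega<\tau\le32d\,h_x(u)/\omega,\qquad t\le\varrho(z_u)<2t .$$

Then $\tau\le32d$ and $s\lesssim t\lesssim R$.

For an interior point $z$ and $e\in M_z$, let $Z(z,e,\tau)$ be the set in Lemma 5.1 with $K'=K\cap(z+2dM_z)$. Its volume is at most $C\tau^2\operatorname{vol}M_z$. On such pairs $(z,e)$ consider the measure

$$d\Lambda=(\operatorname{vol}M_z)^{-2}\,dz\,de,$$

and put

$$U(x,u)=\Big(z_u+\frac M{16d}\Big)\times\Big(\frac{e_u}4+\frac M{16d}\Big).$$

Let $(z,e)\in U(x,u)$. By (M2), we have $e\in M_z$, $x-z\in2dM_z$ and $ct\le\varrho(z)\le Ct$. Furthermore,

$$|\langle u,e\rangle|-|\langle u,x-z\rangle|\ge\frac{\omega}{4d}-\frac{2\omega}{16d}=\frac{\omega}{8d}.$$

By the choice of $\tau$, it follows that $x\in Z(z,e,\tau)$. Thus $U(x,u)$ is contained in

$$\mathcal U_{\tau,t}(x)=\big\{(z,e):\ x\in Z(z,e,\tau),\ ct\le\varrho(z)\le Ct\big\}.$$

Also $\Lambda(U(x,u))\asymp1$ by (M2). Finally, (5.7) and (M2) show that

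$$h_x(u)^{-D}S(x,u)^a\lesssim\tau^{-D}\,h_z(u)^{-D-a}(\operatorname{vol}M_z)^a\qquad\text{for }(z,e)\in U(x,u). \tag{5.8}$$

*Integration over directions.* Let $V_{\tau,t}(x)$ be the part of the integral $V(x)$ which comes from directions with given values of $\tau$ and $t$. Put $N_{\tau,t}(x)=\Lambda(\mathcal U_{\tau,t}(x))$. Averaging (5.8) over $U(x,u)$ and interchanging the integrals gives

$$V_{\tau,t}(x)\lesssim\tau^{-D}\int_{\mathcal U_{\tau,t}(x)}(\operatorname{vol}M_z)^a\int_{\mathbb S}h_z(u)^{-D-a}\,du\,d\Lambda .$$

We have $h_z\ge w_1(z)\ge\varrho(z)$ and $\operatorname{vol}M_z\gtrsim w_1(z)w_2(z)^{d-1}\ge\varrho(z)^{(d+1)/2}$. By (M3), the integrand of the outer integral is therefore at most a constant times

$$\varrho(z)^{-(d-k+a)}(\operatorname{vol}M_z)^{a-1}\lesssim\varrho(z)^{-(d-k+a)-(1-a)(d+1)/2}=\varrho(z)^{-1/q}.$$

The last equality uses $(1-a)(d-1)=k-1$. Hence $V_{\tau,t}(x)\lesssim\tau^{-D}t^{-1/q}N_{\tau,t}(x)$.

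*Integration over $x$.* If $V_{\tau,t}(x)>0$, then $\mathcal U_{\tau,t}(x)$ contains some $U(x,u)$, so $N_{\tau,t}(x)\gtrsim1$. As $q\le1$, we deduce that

$$V(x)^q\le\sum_{\tau,t}V_{\tau,t}(x)^q\lesssim\sum_{\tau,t}\tau^{-Dq}\,t^{-1}N_{\tau,t}(x).$$

Fubini's theorem, Lemma 5.1 and the first claim yield

$$\int N_{\tau,t}(x)\,dx\lesssim\tau^2\operatorname{vol}\{\varrho\le Ct\}\lesssim R^d\tau^2t .$$

Since $2-Dq=q>0$, the sum over $\tau\le32d$ converges. There are $O(\log(eR/s))$ values of $t$, which completes the proof. ∎

**Lemma 5.3.** Let $E=y+T\mathbb B\subset K$, and let $\lambda_1\le\lambda_2$ be the two smallest eigenvalues of $T$. Then

$$b_E\lesssim\lambda_1^{-(d-k+1)}\lambda_2^{-(k-1)},\qquad v_E(\mathbf 1_K)\lesssim\int_{\mathbb S}|Tu|^{-D}S(y,u)^a\,du .$$

*Proof.* Put $\ell=d-k$ and fix $\theta$. Let $T_\theta$ be the positive operator on $\theta$ with $|T_\theta\xi|=|T\xi|$ for $\xi\in\theta$. Then $P_\theta T\mathbb B=T_\theta(\mathbb B\cap\theta)$. Since $\psi$ is radial, the substitution $\zeta=T_\theta\xi$ gives, for $w\in\theta$,

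$$G_E(\theta,y+T_\theta w)=\frac C{\det T_\theta}\int_\theta\Phi(\zeta)e^{i\langle\zeta,w\rangle}\,d\zeta,\qquad\Phi(\zeta)=|T_\theta^{-1}\zeta|^\ell\,\hat\psi(\zeta).$$

The weak derivatives of $|T_\theta^{-1}\zeta|^\ell$ of order $j\le\ell$ are bounded by $C\|T_\theta^{-1}\|^\ell|\zeta|^{\ell-j}$, and $\hat\psi$ is a Schwartz function. So the $L^1$ norm of $\Phi$ and its $L^2$-Sobolev norm of order $\ell$ are both $O(\|T_\theta^{-1}\|^\ell)$. By eigenvalue interlacing, $\|T_\theta^{-1}\|\le1/\lambda_1$ and $\det T_\theta\ge\lambda_1\lambda_2^{k-1}$. The bound on $b_E$ follows.

Let $F(\theta,x)=\operatorname{vol}_\ell(K\cap(x+\theta^\perp))$. For $w\ne0$, the point $P_\theta y-T_\theta w/|w|$ lies in $P_\theta K$. Brunn's theorem thus implies

$$F(\theta,y+T_\theta w)\le(1+|w|)^\ell F(\theta,y).$$

By Plancherel's identity,

$$\int_KG_E(\theta,x)^2\,dx\lesssim F(\theta,y)\,\frac{\|T_\theta^{-1}\|^{2\ell}}{\det T_\theta}\lesssim F(\theta,y)\int_{\xi\in\theta,\,|T\xi|\le1}|\xi|^{2\ell}\,d\xi .$$

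In polar coordinates, the last integral is a constant times $\int_{\mathbb S\cap\theta}|Tu|^{-D}\,du$, because $2\ell+k=D$.

Now let $\theta$ have law $\nu$, and let $u$ be uniform on $\mathbb S\cap\theta$. Then $u$ is uniform on $\mathbb S$. Given $u$, the space $\theta^\perp$ is a uniform $\ell$-dimensional subspace of $u^\perp$. Let $\rho$ be the radial function of $K-y$. By Hölder's inequality, the conditional expectation of $F(\theta,y)$ is

$$C\int_{\mathbb S\cap u^\perp}\rho^\ell\lesssim\Big(\int_{\mathbb S\cap u^\perp}\rho^{d-1}\Big)^{a}\asymp S(y,u)^a .$$

Integrating over $u$ gives the bound on $v_E(\mathbf 1_K)$. ∎

For a convex function $\varphi$ on $K$, write $\delta_w^2\varphi(x)=\varphi(x+w)+\varphi(x-w)-2\varphi(x)$ and

$$\beta(x,\eta)=\frac1{\operatorname{vol}(\eta M_x)}\int_{\eta M_x}\delta_w^2\varphi(x)\,dw .$$

**Lemma 5.4.** Suppose that $\varphi$ has oscillation at most $L_0$ on $K$. Then, for $0<\eta\le1/12$ and $s>0$,

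$$\int_{\{\varrho\ge s\}}W(x)^q\beta(x,\eta)\,dx\lesssim L_0\eta^2\int_{\{\varrho\ge cs\}}W^q .$$

*Proof.* We may assume that $0\le\varphi\le L_0$. Fix an interior point $z$. Let $\chi$ be the convolution of the indicator of $z+\frac5{12}M_z$ with $\psi_E$, where $E=\frac1{12}T_z\mathbb B$. Then $\chi=1$ on $z+M_z/3$, and $\chi$ vanishes outside $z+M_z/2$. For $w\in2\eta M_z$ we have $|\delta^2_w\chi|\lesssim\eta^2$. Since $\delta_w^2\varphi\ge0$,

$$\int_{z+M_z/3}\delta_w^2\varphi\le\int\chi\,\delta_w^2\varphi=\int_K\varphi\,\delta_w^2\chi\lesssim L_0\eta^2\operatorname{vol}M_z .$$

For $x\in z+M_z/3$, (M2) shows that $\beta(x,\eta)$ is at most a constant times the average of $\delta^2_w\varphi(x)$ over $w\in2\eta M_z$. Hence

$$\int_{z+M_z/3}\beta(x,\eta)\,dx\lesssim L_0\eta^2\operatorname{vol}M_z. \tag{5.9}$$

Every $z\in x+M_x/6$ satisfies $x\in z+M_z/3$. By (M2), we therefore have for $\varrho(x)\ge s$ that

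$$W(x)^q\lesssim\int_{\{\varrho\ge cs\}}\mathbf 1\{x\in z+M_z/3\}\,\frac{W(z)^q}{\operatorname{vol}M_z}\,dz .$$

Multiply by $\beta(x,\eta)$, integrate over $x$, and apply (5.9). ∎
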